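\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\haus}{\mathscr{H}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bD}{\boldsymbol{\Delta}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}
\DeclareMathOperator{\RCD}{RCD}
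\DeclareMathOperator{\Osc}{Osc}
\DeclareMathOperator{\Exc}{Exc}

\begin{document}
\title[Sharp biLipschitz boundary regularity]{Sharp biLipschitz boundary regularity for spaces with Ricci bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that a ball $B_{16}(p)$ in a noncollapsed $\RCD(-\delta(N-1),N)$ space is $\delta$-close to a Euclidean half ball in the Gromov--Hausdorff sense. We prove that $B_2(p)$ is $(1+C(N)\delta)$-biLipschitz to an open subset of $\R^N_+$. This replaces the biH\"older charts in the $\eps$-regularity theorem of Bru\`e, Naber and Semola by almost isometric ones, and the linear rate is optimal.

It follows that, outside a closed set of codimension two, a noncollapsed $\RCD$ space is a Lipschitz manifold with boundary. Moreover, such a space at Gromov--Hausdorff distance $\delta$ from a fixed smooth compact manifold with boundary is $(1+C\sqrt\delta)$-biLipschitz to it. This exponent is also optimal.
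\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the metric structure of a noncollapsed $\RCD(K,N)$ space $(X,\dist,\haus^N)$ near its boundary. Throughout, $N\ge2$. We obtain
\begin{itemize}
\item biLipschitz charts up to the boundary, with distortion of optimal order;
\item stability in the Lipschitz distance for spaces with boundary, with optimal rates.
\end{itemize}

\subsection{Boundaries and charts}

Let $\mathcal S^k$ be the set of points at which no tangent cone splits off $\R^{k+1}$. Following \cite{DPG18}, the boundary $\partial X$ is the closure of $\mathcal S^{N-1}\setminus\mathcal S^{N-2}$. We call a map $F$ an \emph{$\eps$-chart} if it is open and
\[
(1+\eps)^{-1}\dist(x,y)\le \dist(F(x),F(y))\le(1+\eps)\dist(x,y).
\]
A \emph{$\delta$-isometry} is a map with $\delta$-dense image that changes distances by at most $\delta$. Two spaces at Gromov--Hausdorff distance less than $\delta$ are related by a $2\delta$-isometry.

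Almost Euclidean balls have biH\"older charts by \cite{CC97,KM21}, and Cheeger and Colding asked whether biLipschitz charts exist. The recent preprint \cite{O26} gives such charts around interior regular points, with a biLipschitz constant depending on $N$. For Alexandrov spaces, almost isometric interior charts go back to \cite{BGP92}; see \cite{JL26} for linear rates.

At the boundary, Bru\`e, Naber and Semola \cite[Theorem 1.2]{BNS22} proved the following. If $B_{16}(p)$ is $\delta(N,\eps)$-close to a half ball, then $\partial X\cap B_1(p)$ is rectifiable and Ahlfors regular with constants $1\pm\eps$, and there is an open map $F:B_1(p)\to\R^N_+$ with
\[
(1-\eps)\dist(x,y)^{1+\eps}\le|F(x)-F(y)|\le C(N)\dist(x,y).
\]
Their $\delta(N,\eps)$ comes from compactness and is not explicit.

\subsection{A sharp $\eps$-regularity theorem at the boundary}

Our main result removes the H\"older loss, brings both constants close to one, and determines their dependence on $\delta$.

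\begin{theorem}[Sharp $\eps$-regularity]\label{thm:main}
There are $\delta(N)>0$ and $C=C(N)$ with the following property. Let $(X,\dist,\haus^N)$ be an $\RCD(-\delta(N-1),N)$ space with $0<\delta\le\delta(N)$, and let $\Psi:B_{16}(p)\to B^{\R^N_+}_{16}(0)$ be a $\delta$-isometry. Then:
\begin{itemize}
\item[(i)] (BiLipschitz structure) there is a $C\delta$-chart $F:B_2(p)\to\R^N_+$ with
\[
|F-\Psi|\le C\delta,\qquad F^{-1}(\partial\R^N_+)=\partial X\cap B_2(p),\qquad F(B_2(p))\supset B^{\R^N_+}_{2-C\delta}(F(p));
\]
\item[(ii)] (Ahlfors regularity) for $x\in\partial X\cap B_1(p)$ and $0<r<1$,
\[
\bigl|\haus^{N-1}(\partial X\cap B_r(x))-\omega_{N-1}r^{N-1}\bigr|\le C\delta\, r^{N-1}.
\]
\end{itemize}
\end{theorem}

\begin{remark}\label{rm:sharp}
An $\eps$-chart changes volume densities by a factor of at most $(1+\eps)^{2N}$. A Euclidean wedge of angle $\pi-\delta$ has density $\frac12(1-\delta/\pi)$ on its edge. An $\eps$-chart around a point of the edge therefore has $\eps\ge c(N)\delta$, so the rate in (i) is optimal.
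\end{remark}

We parametrize $\partial X$ by $N-1$ harmonic functions. These may degenerate at small scales, and we compensate by deforming their target one scale at a time. In the interior this strategy is that of \cite{O26}. That work also contains an interior form of the two point estimate (H5) below, likewise derived from Poisson replacements of squared distances, with roots in the sharp cone splitting of \cite{CJN21}. We use no result of \cite{O26}.

Three further ingredients give Theorem \ref{thm:main}. First, each deformation is proportional to the current error in the metric, so it reduces errors of both signs. This produces constants close to one. Second, a Pythagorean identity with linear error supplies the normal coordinate. We need neither a doubling theorem nor the Laplacian bound asked for in \cite[Open Question 7.3]{BNS22}. Third, an absorption argument converts closeness to a half ball into analytic estimates with no loss in $\delta$.

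\subsection{Structure of spaces with boundary}

The next statement improves the H\"older atlas of \cite[Theorem 1.4]{BNS22}.

\begin{theorem}[Boundary structure]\label{thm:structure}
Let $(X,\dist,\haus^N)$ be an $\RCD(K,N)$ space and let $\eps>0$. There is a closed set $C_\eps\subset\mathcal S^{N-2}$, hence of Hausdorff dimension at most $N-2$, such that $X\setminus C_\eps$ is a manifold with boundary $\partial X\setminus C_\eps$ and has an atlas of $\eps$-charts. In particular, $\partial X\setminus C_\eps$ is a Lipschitz $(N-1)$-manifold.
\end{theorem}

By \cite[Theorem 8.2]{BNS22}, Theorem \ref{thm:main} also gives $\eps$-charts inside balls centered on $\partial X$ with almost half the Euclidean volume. We claim no rate under this local hypothesis. Under its global version the rate is linear, and is optimal by Remark \ref{rm:sharp}.

\begin{theorem}\label{thm:global}
Let $(X,\dist,\haus^N)$ be an $\RCD(0,N)$ space with $\partial X\ne\emptyset$. Suppose that
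\[
\lim_{R\to\infty}\frac{\haus^N(B_R(p))}{\omega_NR^N}\ge\frac12-\delta,\qquad 0<\delta\le\delta(N).
\]
Then there is a $C(N)\delta$-chart from $X$ onto $\R^N_+$.
\end{theorem}

\subsection{Stability in the Lipschitz distance}

\begin{theorem}[Stability]\label{thm:stability}
Let $M$ be a compact connected smooth Riemannian $N$-manifold with boundary. If $(X,\dist,\haus^N)$ is an $\RCD(-(N-1),N)$ space and $\dist_{GH}(X,M)<\delta\le\delta(M)$, then there is a $C(M)\sqrt\delta$-chart from $X$ onto $M$ that takes $\partial X$ onto $\partial M$.
\end{theorem}

In particular, the intrinsic distances on the two boundaries agree up to a factor $1+C(M)\sqrt\delta$. To see that the exponent is optimal, cut a cap of height $\delta$ from the Euclidean unit ball. This creates an edge of density at most $\frac12-c\sqrt\delta$, and Remark \ref{rm:sharp} applies.

\subsection{Plan of the paper}

Section \ref{sec:prelim} collects known results. Section \ref{sec:split} estimates harmonic coordinates at all scales, and Section \ref{sec:correct} corrects them. Section \ref{sec:GH} builds such coordinates from a $\delta$-isometry. These sections treat interior balls together with boundary balls, because we need interior charts on Whitney balls. We prove Theorem \ref{thm:main} in Section \ref{sec:boundary} and the other theorems in Section \ref{sec:conseq}.

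\section{Preliminaries}\label{sec:prelim}

From now on $\meas=\haus^N$, and $X$ is $\RCD(-\delta(N-1),N)$ with $\delta>0$ small. The constants $C,c$ and those in $O(\cdot)$ depend only on $N$. We distinguish the \emph{interior case} and the \emph{boundary case}, in which respectively
\[
(\HH,\Sigma,n)=(\R^N,X,N)\qquad\text{and}\qquad(\HH,\Sigma,n)=(\R^N_+,\partial X,N-1).
\]
We view $\R^n$ as a subset of $\HH$, with orthogonal projection $\pi:\HH\to\R^n$. We write
\[
\rho_x=\tfrac12\dist(x,\cdot)^2,\qquad T_xf=\nabla\rho_x\cdot\nabla f,\qquad G_u=(\nabla u_i\cdot\nabla u_j)_{ij}.
\]
Integrals are taken with respect to $\meas$ unless stated otherwise. Harmonic functions on $\R^N_+$ satisfy the Neumann condition.

\subsection{Calculus tools}

We use freely the doubling, Poincar\'e, Sobolev and weak Harnack inequalities, the local maximum principle, the Sobolev-to-Lipschitz property, and cut-off functions with bounded Laplacian \cite{MN19}. Along a noncollapsed converging sequence, locally bounded harmonic functions subconverge, locally uniformly and strongly in $W^{1,2}_{\rm loc}$, to a harmonic function \cite{AH18}.

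If $\Delta f$ is constant on $B_r$, then $|\nabla f|\le C(r^{-1}\fint_{B_r}|f|+r|\Delta f|)$ on $B_{r/2}$ \cite{J14}. For two such functions, $\nabla f\cdot\nabla h$ lies in $W^{1,2}_{\rm loc}$ and has a measure valued Laplacian. Put
\[
\mu(f,h)=\bD(\nabla f\cdot\nabla h)+\bigl(4N\delta\,\nabla f\cdot\nabla h-\tfrac2N\Delta f\,\Delta h\bigr)\meas,\qquad\mu(f)=\mu(f,f).
\]
Bochner's inequality \cite{EKS15,S14,G18}, localized by cut-off functions, gives $\mu(f)\ge2N\delta|\nabla f|^2\meas$. For harmonic $f$ it also gives $\mu(f)\ge2|\nabla|\nabla f||^2\meas$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
|\bD(\nabla f\cdot\nabla h)|(B)\le3\sqrt{\mu(f)(B)\,\mu(h)(B)}\qquad\text{if $f$ is harmonic}.
\end{equation}

Laplacian comparison \cite{G15} reads $\bD\rho_x\le(N+C\delta\rho_x)\meas$. Fix a smooth nonincreasing function $\varphi$ that equals $1$ on $(-\infty,\frac14]$ and vanishes exactly on $[1,\infty)$. Set
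\[
\kappa(x,r)=r^{-N}|N\meas-\bD\rho_x|(B_r(x)),\qquad V(x,r)=r^{-N}\int\varphi(2\rho_x/r^2),
\]
and $V_\HH=\int_\HH\varphi(|y|^2)\di y$. Integration by parts gives
\[
-r\partial_rV=r^{-N}\int\varphi(2\rho_x/r^2)\di(N\meas-\bD\rho_x).
\]
The volume density is at most $1$ on $X$ \cite{DPG18} and at most $\frac12$ on $\partial X$ \cite[Remark 6.4]{BNS22}. Hence
\begin{equation}\label{eq:drop}
c\int_0^{R/2}\kappa(x,r)\frac{\di r}r\le V_\HH-V(x,R)+C\delta\qquad\text{for }x\in\Sigma,\ R\le10.
\end{equation}

The next two lemmas follow \cite{BG89} and \cite{J61}. We apply the first mostly to the difference between a function and its harmonic replacement.

\begin{lemma}\label{lem:L1}
Let $B=B_r(x)$ with $r\le10$, $\meas(B)\ge cr^N$ and $X\neq B_{3r/2}(x)$. If $f\in W^{1,2}_0(B)$ has a measure valued Laplacian in $B$, then $\fint_B(|f|+r|\nabla f|)\le Cr^{2-N}|\bD f|(B)$.
\end{lemma}

\begin{proof}
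Normalize $r=|\bD f|(B)=1$. Testing with truncations gives $\int_{\{|f|\le\lambda\}}|\nabla f|^2\le\lambda$. The Sobolev inequality then gives $\meas(|f|>\lambda)\le C\lambda^{-q}$ for some $q=q(N)>1$. Thus $\meas(|\nabla f|>t)\le\lambda t^{-2}+C\lambda^{-q}$. Choose $\lambda=t^{2/(1+q)}$ and integrate in $t$.
\end{proof}

\begin{lemma}\label{lem:iso}
Let $B_{cr}(y)\subset S\subset B_r(y)\subset\R^N$. A map $f:S\to\R^N$ that changes distances by at most $\eps r$ is $C\eps r$-close to an isometry.
\end{lemma}

\begin{proof}
Assume that $r=1$, $y=f(y)=0$ and $\eps$ is small. By polarization, $f(z)\cdot f(z')=z\cdot z'+O(\eps)$. So the vectors $\frac2cf(\frac c2e_i)$ are $C\eps$-close to an orthonormal basis. Taking $z'=\frac c2e_i$ gives the claim.
\end{proof}

We shall use two elementary facts on charts between proper length spaces. By connectedness, the image of $B_r(x)$ under an $\eps$-chart $F$ contains $B_{r/(1+\eps)}(F(x))$. Also, for small $\eps$, a map $B^\HH_{2r}(y)\to\HH$ that is locally an $\eps$-chart is an $\eps$-chart on $B^\HH_r(y)$. Indeed, lifting segments produces a $(1+\eps)$-Lipschitz inverse branch on the ball of radius $2r/(1+\eps)$.

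\subsection{Flat balls}

We call $B_{16}(p)$ \emph{$\eta$-flat} if it has an $\eta$-isometry to $B^\HH_{16}(0)$. We write $o(1)$ for quantities that tend to zero with $\eta+\delta$, uniformly in the space, the point and the scale. We always take $\eta+\delta$ small in terms of $N$. The $\eta$-isometry sends $p$ within $o(1)$ of $0$, since the image of $p$ lies within $16+2\eta$ of both points $\pm16e_1$.

The following summarizes \cite{DPG18,KM21} and \cite[Proposition 3.13, Lemma 7.1, Theorems 3.8, 8.1 and 8.4]{BNS22}.

\begin{proposition}\label{prop:flat}
Let $B_{16}(p)$ be $\eta$-flat.
\begin{itemize}
\item[(a)] The set $\Sigma\cap B_{15}(p)$ is a topological $n$-manifold. For $x$ in this set and $r\le\frac12$, there is an $o(1)r$-isometry $\Psi_{x,r}:B_r(x)\to B_r^\HH(0)$ that sends $x$ to $0$ and $\Sigma\cap B_r(x)$ within Hausdorff distance $o(1)r$ of $B_r^{\R^n}(0)$.
\item[(b)] Let $u:B_8(p)\to\R^n$ be harmonic with $\fint_{B_8(p)}|G_u-I|\le\delta$. On $\Sigma\cap B_7(p)$ it changes distances by $o(1)$. For $x$ in this set and $r\le\frac14$, the matrix $\bar G=\fint_{B_r(x)}G_u$ is invertible, and $v=\bar G^{-1/2}(u-u(x))$ satisfies $\fint_{B_r(x)}|G_v-I|=o(1)$. One can choose $\Psi_{x,r}$ so that $|v-\pi\Psi_{x,r}|\le o(1)r$ on $B_{r/2}(x)$.
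\end{itemize}
\end{proposition}

In particular, $u$ is injective on $\Sigma\cap B_7(p)$, and hence open there by invariance of domain. By connectedness, $v(\Sigma\cap B_{r/2}(x))\supset B_{r/3}(0)$ for $x\in\Sigma\cap B_6(p)$.

Let $\cU$ be the linear span of $u_1,\dots,u_n$. For $x\in\Sigma\cap B_6(p)$ and $r\le10^{-3}$ put
\[
\varpi=(1-2\rho_x/r^2)_+^3,\qquad\langle f,h\rangle_{x,r}=\frac{\int\varpi\,\nabla f\cdot\nabla h}{\int\varpi}.
\]
By (b), the associated norm on $\cU$ changes by a factor $1+o(1)$ when $x$ moves by at most $r$ and $r$ changes by a bounded factor. For $f\in\cU$ of norm one we also have
\begin{equation}\label{eq:basic}
\sup_{B_{20r}(x)}|\nabla f|\le C,\qquad\inf_{c\in\R}\fint_{B_r(x)}|f-c|\ge\frac rC,\qquad r^{2-N}\mu(f)(B_{10r}(x))=o(1).
\end{equation}
The last bound follows by testing $\bD(|\nabla f|^2-1)$ with a cut-off function. Define
\[
\Osc(\phi,r)=\inf_{c\in\R}\fint_{B_r(x)}|\phi-c|,\qquad\Exc(\phi,r)=r^{-1}\inf_{f\in\cU}\Osc(\phi-f,r).
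\]

\begin{lemma}\label{lem:compact}
There is $\theta=\theta(N)\le10^{-4}$ such that the following hold for $u,x,r,v$ as above, if $\eta+\delta$ is small. Here $\phi$ is harmonic on the largest ball appearing in each statement.
\begin{itemize}
\item[(i)] $\Osc(\phi,\theta r)\le\frac1{100}\Osc(\phi,r)$ and $\Exc(\phi,\theta r)\le\frac1{100}\Exc(\phi,r)$.
\item[(ii)] If $\langle\phi,f\rangle_{x,r}=0$ for all $f\in\cU$, then $\fint_{B_{2r}(x)}|\nabla\phi|^2\le Cr^{2-N}\mu(\phi)(B_{2r}(x))$.
\item[(iii)] $\fint_{B_{\theta r}(x)}|\nabla\phi|\le\frac\theta4\fint_{B_r(x)}|\nabla\phi|+C\fint_{B_r(x)}|\nabla\phi\cdot\nabla v|$.
\end{itemize}
\end{lemma}

\begin{proof}
We argue by contradiction, with $r$ rescaled to $1$, $\eta+\delta\to0$ and $C\to\infty$. The balls converge to balls of $\HH$, and $v$ converges to $\pi$. In each case the normalized functions $\phi$ subconverge, up to additive constants, to a harmonic function $\phi_\infty$. It is smooth after even reflection.

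(i) The first inequality follows from the gradient estimate. For the second, subtract a best approximation and normalize $\Exc(\phi,1)=\fint_{B_1}|\phi|=1$. The linear part of $\phi_\infty$ at $0$ factors through $\pi$. Hence $\limsup\Exc(\phi,\theta)\le C(N)\theta$, a contradiction for small $\theta$.

(ii) Normalize the left side to $1$. Then $|\nabla\phi|\to1$ in $L^2(B_2)$ by the Poincar\'e inequality. So $|\nabla\phi_\infty|=1$, and $\phi_\infty$ is a nonconstant affine function of $\pi$. This contradicts the orthogonality.

(iii) Normalize $\fint_{B_1}|\nabla\phi|=1$. Then $\nabla\phi_\infty\cdot\nabla\pi=0$. Together with the Neumann condition, this forces $\phi_\infty$ to be constant. So the left side tends to $0<\theta/4$.
\end{proof}

We fix this $\theta$ and set $r_k=\theta^{k+1}$ for $k\ge0$.

\section{Splitting maps at all scales}\label{sec:split}

This section shows that harmonic coordinates which are accurate to order $\delta$ at the top scale remain so at every scale, after a linear normalization. It also determines the directions in which the normalization can change.

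\begin{definition}\label{def:adapted}
Let $B_{16}(p)$ be $\eta$-flat and $Z=\Sigma\cap B_6(p)$. A harmonic map $u:B_8(p)\to\R^n$ is \emph{$\delta$-adapted} if, for all $x,y\in Z$:
\begin{itemize}
\item[(A1)] $\fint_{B_8(p)}|G_u-I|\le\delta$;
\item[(A2)] $\int_0^{1/4}\kappa(x,r)\frac{\di r}r\le\delta$;
\item[(A3)] $\inf_{c\in\R^n}\fint_{B_{1/4}(x)}|T_xu-u-c|\le\delta$;
\item[(A4)] in the boundary case, $\inf_{\xi\in\R^n}\fint_{B_{1/4}(x)}|\nabla(\rho_x-\rho_y-\xi\cdot u)|\le\delta$.
\end{itemize}
\end{definition}

Let $u$ be $\delta$-adapted and $x\in Z$. Let $g_{x,k}$ be the inverse of the matrix $(\langle u_i,u_j\rangle_{x,r_k})$, and write $|e|_{x,k}^2=g_{x,k}(e,e)$ for $e\in\R^n$. Set
\begin{gather*}
v_{x,k}=g_{x,k}^{1/2}(u-u(x)),\qquad\zeta_{x,k}=\rho_x-\tfrac12|v_{x,k}|^2,\\
\sigma_k(x)^2=2^{-k}\delta+\sum_{j\ge0}2^{-|j-k|}\kappa(x,10r_j),\qquad\delta_k=\sup_Z\sigma_k^2.
\end{gather*}
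Both $\sigma_k^2$ and $\delta_k$ change by a factor of at most $2$ from $k$ to $k+1$. By (A2), $\delta_k\le C\delta$.

\begin{theorem}\label{thm:scales}
There are Euclidean norms $\tau_{x,k}$ on $\R^n$ such that, for $x,y\in\Sigma\cap B_{5.5}(p)$ with $\dist(x,y)\le r_k$, for $l\in\{k,k+1\}$ and for $e,e'\in\R^n$:
\begin{itemize}
\item[(H1)] $|g_{x,0}-I|\le C\delta$ and $\sum_j\sigma_j(x)^2\le C\delta$;
\item[(H2)] $\sigma_k(x)|e|_{x,k}\le\tau_{x,k}(e)\le C\sqrt{\delta_k}\,|e|_{x,k}$ and $\tau_{x,k}\le3\tau_{x,k+1}$;
\item[(H3)] $|g_{y,l}(e,e')-g_{x,k}(e,e')|\le C\tau_{x,k}(e)\tau_{x,k}(e')$;
\item[(H4)] $\tau_{y,k}(e)\le C(\tau_{x,k}(e)+\sigma_k(y)|e|_{x,k})$;
\item[(H5)] $\tau_{x,k}(u(y)-u(x))\le Cr_k(\sigma_k(x)+\sigma_k(y))$.
\end{itemize}
Moreover,
\begin{equation}\label{eq:linear}
\fint_{B_{4r_k}(x)}\bigl(|G_{v_{x,k}}-I|+r_k^{-1}|T_xv_{x,k}-v_{x,k}|\bigr)\le C\delta_k .
\end{equation}
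\end{theorem}

\begin{proof}
Property (H1) follows from (A1) and (A2). Until Step 6 we work on $\cU$, with $x,y\in Z$. We write $\langle\cdot,\cdot\rangle_k$ and $|\cdot|_k$ for the scalar product and norm at $(x,r_k)$, and we omit $x$ when possible.

Let $\psi=\frac18r_k^2(1-2\rho_x/r_k^2)_+^4$, so that $\psi'=-\varpi$ as functions of $\rho_x$. For harmonic $f,h$ put
\[
a_k(f,h)=\frac{\int\psi\di\mu(f,h)}{2\int\varpi},\qquad a_k(f)=a_k(f,f)^{1/2}.
\]
Let $E_k$ be the nonnegative symmetric operator on $(\cU,|\cdot|_k)$ with $\langle E_kf,f'\rangle_k=a_k(f,f')$. For $f\in\cU$ define
\[
\tau_k(f)^2=\sum_{j=0}^k4^{j-k}\bigl(a_j(f)^2+\sigma_j^2|f|_j^2\bigr).
\]
Then $\tau_k\le2\tau_{k+1}\le C\tau_k$, and $\tau_k\le o(1)|\cdot|_k$ by \eqref{eq:basic}. Using $a_{k-1}$ if $k\ge1$, and (A1) with a cut-off function if $k=0$, we get
\begin{equation}\label{eq:mass}
r_k^{2-N}\mu(f)(B_{10r_k}(x))\le C\tau_k(f)^2.
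\end{equation}

\step{Step 1. Oscillation of the Gram matrix.}
Let $\phi=\nabla f\cdot\nabla f'$ with $f,f'\in\cU$. By \eqref{eq:CS}, \eqref{eq:mass} and Lemma \ref{lem:L1}, $\phi$ is within $C\tau_k(f)\tau_k(f')$ of a harmonic function, in mean on $B_{4r_k}(x)$. Lemma \ref{lem:compact}(i) gives
\[
\Osc(\phi,4r_{k+1})\le\tfrac1{100}\Osc(\phi,4r_k)+C\tau_k(f)\tau_k(f').
\]
Starting from (A1), induction yields
\begin{equation}\label{eq:osc}
\Osc(\nabla f\cdot\nabla f',4r_k)\le C\tau_k(f)\tau_k(f').
\end{equation}

\step{Step 2. The radial derivative.}
Let $r=r_k$, and let $b_x$ solve $\Delta b_x=N$ with $b_x-\rho_x\in W^{1,2}_0(B_{10r}(x))$. Lemma \ref{lem:L1} gives
\begin{equation}\label{eq:b}
\fint_{B_{10r}(x)}\bigl(|b_x-\rho_x|+r|\nabla(b_x-\rho_x)|\bigr)\le C\sigma_k^2r^2 .
\end{equation}
Hence $|\nabla b_x|\le Cr$ on $B_{8r}(x)$. Since $|\nabla\rho_x|^2=2\rho_x$, the function $|\nabla b_x|^2-2b_x$ has mean modulus at most $C\sigma_k^2r^2$ there. Testing its Laplacian with a cut-off function gives
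\begin{equation}\label{eq:mub}
\mu(b_x)(B_{6r}(x))\le C\sigma_k^2r^N .
\end{equation}
Apply \eqref{eq:CS} and Lemma \ref{lem:L1} to $\nabla b_x\cdot\nabla f$, and use \eqref{eq:b}. This shows that $T_xf$ is within $Cr\sigma_k\tau_k(f)$ of a harmonic function, in mean on $B_{4r}(x)$. The induction of Step 1, now starting from (A3), gives
\begin{equation}\label{eq:exc}
\Exc(T_xf,4r_k)\le C\sigma_k\tau_k(f).
\end{equation}

\step{Step 3. Identifying the best approximation.}
We claim that, for $f\in\cU$ and any Lipschitz harmonic function $h$ on $B_{2r_k}(x)$,
\begin{gather}
|a_k(f,h)-\langle E_kf,h\rangle_k|\le C\sigma_k\tau_k(f)\|\nabla h\|_\infty,\label{eq:K}\\
\Osc(T_xf-f-E_kf,4r_k)\le Cr_k\sigma_k\tau_k(f).\label{eq:hom}
\end{gather}
Normalize $r_k=|f|_k=\|\nabla h\|_\infty=1$, and subtract constants so that $f(x)=h(x)=0$. For a function $\chi$ of $\rho_x$ put $\cL\chi=N\chi'+2\rho_x\chi''$. Let $\chi\in\{\psi,\varpi\}$, and let $\phi\in W^{1,2}\cap L^\infty$ have a measure valued Laplacian. The chain rule gives
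\begin{equation}\label{eq:parts}
\int\chi\di\bD\phi=\int\phi\,\cL\chi+O(\sigma_k^2\|\phi\|_\infty).
\end{equation}
We have $\cL\varpi=-(\cL\psi+2\varpi)'$. Since $f$ is harmonic, it follows that
\[
\int h\,T_xf\,\cL\varpi=\int(\cL\psi+2\varpi)\nabla f\cdot\nabla h.
\]
Applying \eqref{eq:parts} to the pairs $(\varpi,fh)$ and $(\psi,\nabla f\cdot\nabla h)$, we obtain
\[
\int h\,(T_xf-f)\,\cL\varpi=\int\psi\di\mu(f,h)+O(\sigma_k^2).
\]
By \eqref{eq:exc}, $T_xf-f=f^*+c+O(\sigma_k\tau_k(f))$ in $L^1(B_4(x))$, with $f^*\in\cU$ and $f^*+c$ bounded. By \eqref{eq:parts} again, the left side above equals $2\int\varpi\nabla f^*\cdot\nabla h+O(\sigma_k\tau_k(f))$. This is \eqref{eq:K} with $f^*$ in place of $E_kf$. Taking $h\in\cU$ shows that $|f^*-E_kf|_k\le C\sigma_k\tau_k(f)$, and both claims follow.

\step{Step 4. Comparing consecutive scales.}
Put $f_k=f+E_kf$. By \eqref{eq:hom}, $T_xf$ is approximated on $B_{4r_k}(x)$ by $f_k-f_k(x)+c_k$ for a constant $c_k$. Two consecutive approximations differ by a harmonic function, so
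\[
|E_{k+1}f-E_kf|_k+r_k^{-1}|c_{k+1}-c_k|\le C\sigma_k\tau_k(f).
\]
Since $|c_j|\le Cr_j|f|_j\to0$, summation gives
\begin{equation}\label{eq:hom2}
\fint_{B_{4r_k}(x)}|T_xf-f_k+f_k(x)|\le C\sum_{j\ge k}r_j\sigma_j\tau_j(f)\le Cr_k\sigma_k|f|_k .
\end{equation}
Next, $\tau_k(E_kf)\le|E_kf|_k\le o(1)a_k(f)$. Hence \eqref{eq:osc} gives
\[
|\langle E_kf,f\rangle_{k+1}-\langle E_kf,f\rangle_k|\le o(1)\tau_k(f)^2.
\]
Put $s_k=\sigma_k^2|f|_k^2$, so that $s_k\le3s_{k+1}$. Omitting the argument $f$, we have shown that
\[
|a_{k+1}^2-a_k^2|\le\tfrac1{100}\tau_k^2+Cs_k .
\]
We deduce that, for a large constant $C_*=C_*(N)$,
\begin{equation}\label{eq:slow}
\tau_k(f)^2\le2a_k(f)^2+C_*\sigma_k^2|f|_k^2 .
\end{equation}
This is clear for $k=0$. If it holds for $k$, then $\tau_k^2\le\frac{50}{49}\bigl(2a_{k+1}^2+3(2C+C_*)s_{k+1}\bigr)$. Inserting this in $\tau_{k+1}^2=\frac14\tau_k^2+a_{k+1}^2+s_{k+1}$ proves it for $k+1$.

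\step{Step 5. The two point estimate.}
Let $\dist(x,y)\le r=r_k$ and $\varsigma=\sigma_k(x)+\sigma_k(y)$. The function $h=(b_x-b_y)/r$ is harmonic on $B_{4r}(x)$ with $|\nabla h|\le C$. By \eqref{eq:mub}, $r^{2-N}\mu(h)(B_{4r}(x))\le C\varsigma^2$. Let $\xi$ be the $\langle\cdot,\cdot\rangle_k$-projection of $h$ onto $\cU$. By \eqref{eq:K},
\[
a_k(\xi)^2=\langle E_k\xi,h\rangle_k\le a_k(\xi)a_k(h)+C\varsigma\tau_k(\xi)\le C\varsigma\tau_k(\xi).
\]
So $\tau_k(\xi)\le C\varsigma$ by \eqref{eq:slow}. Lemma \ref{lem:compact}(ii) and \eqref{eq:mass} now give $\fint_{B_{2r}(x)}|\nabla(h-\xi)|\le C\varsigma$.

Let $f\in\cU$ with $|f|_k=1$. By the last bound, \eqref{eq:b} and \eqref{eq:osc}, we have $T_xf-T_yf=r\langle\xi,f\rangle_k+O(r\varsigma)$ in mean on $B_{2r}(x)$. Put $f^x=f+E_{x,k}f$ and $f^y=f+E_{y,k}f$. By \eqref{eq:hom2}, the harmonic function
\[
f^x-f^x(x)-f^y+f^y(y)-r\langle\xi,f\rangle_k
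\]
has mean modulus at most $Cr\varsigma$ on $B_{2r}(x)$. Evaluating it at $y$ gives
\[
f^x(y)-f^x(x)=r\langle\xi,f\rangle_k+O(r\varsigma).
\]
Define $\xi^*\in\cU$ by $r\langle\xi^*,f\rangle_k=f(y)-f(x)$ for all $f\in\cU$. We have proved that $|(I+E_k)\xi^*-\xi|_k\le C\varsigma$. The operator $(I+E_k)^{-1}$ does not increase $a_k$, so $a_k(\xi^*)\le C\varsigma$. By \eqref{eq:slow},
\begin{equation}\label{eq:well}
\tau_k(\xi^*)\le C\varsigma .
\end{equation}

\step{Step 6. Conclusion.}
For $e\in\R^n$ define $\tau_{x,k}(e)=\tau_k(f)$, where $f=(g_{x,k}e)\cdot u$. Then \eqref{eq:well} is (H5). By Proposition \ref{prop:flat} we can choose $y_1,\dots,y_n\in Z\cap B_{r_k}(x)$ so that the vectors $2(u(y_i)-u(x))/r_k$ are almost orthonormal for $g_{x,k}$. Thus (H5) gives $\tau_{x,k}\le C\sqrt{\delta_k}|\cdot|_{x,k}$. Inserting this in \eqref{eq:osc} and in the first inequality of \eqref{eq:hom2} proves \eqref{eq:linear}.

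Finally, put $\tilde f=(g_{y,l}e)\cdot u$ and $f'=(g_{x,k}e')\cdot u$. By \eqref{eq:osc}, the bilinear form $D=\langle\cdot,\cdot\rangle_{x,r_k}-\langle\cdot,\cdot\rangle_{y,r_l}$ is bounded by $C\tau_k(\cdot)\tau_k(\cdot)$. We have
\[
\langle\tilde f-f,\cdot\rangle_{y,r_l}=D(f,\cdot),\qquad(g_{y,l}-g_{x,k})(e,e')=D(\tilde f,f').
\]
The first identity gives $|\tilde f-f|_k\le o(1)\tau_k(f)$. This completes (H2), and the second identity then gives (H3). By \eqref{eq:mass}, $a_{y,j}(f)\le C\tau_{x,j}(f)$ for $j\le k$, which gives (H4).
\end{proof}

In the half space, $\zeta_{x,k}$ is half the squared height and does not depend on the boundary point $x$. The next proposition is a quantitative form of this fact.

\begin{proposition}[Pythagorean identity]\label{prop:pyth}
In the boundary case, let $x,y,k$ be as in Theorem \ref{thm:scales}. Write $r=r_k$, $\zeta=\zeta_{x,k}$ and $B=B_{4r}(x)$. Then
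\begin{gather}
r^{-N}|\bD\zeta-\meas|(B)+\fint_B\Bigl(r^{-1}|\nabla\zeta\cdot\nabla v_{x,k}|+r^{-2}\bigl||\nabla\zeta|^2-2\zeta\bigr|\Bigr)\le C\delta_k,\label{eq:zeta}\\
\fint_{B_{2r}(x)}\bigl(|\zeta_{x,k}-\zeta_{y,k}|+r|\nabla(\zeta_{x,k}-\zeta_{y,k})|\bigr)\le C\delta_kr^2.\label{eq:pyth}
\end{gather}
\end{proposition}

\begin{proof}
With $v=v_{x,k}$ we have
\begin{gather*}
\bD\zeta=\bD\rho_x-(\operatorname{tr}G_v)\meas,\qquad\nabla\zeta\cdot\nabla v=T_xv-G_vv,\\
|\nabla\zeta|^2=2\rho_x-2v\cdot T_xv+G_v(v,v).
\end{gather*}
So \eqref{eq:zeta} follows from \eqref{eq:linear}.

For $j\le k$ put $\Upsilon_j=\zeta_{x,j}-\zeta_{y,j}$ and $\Gamma_j=\fint_{B_{2r_j}(x)}|\nabla\Upsilon_j|$. Pair the gradient in (A4) with $\nabla u$ and use \eqref{eq:linear} at $x$ and at $y$. This shows that an optimal $\xi$ in (A4) equals $u(y)-u(x)+O(\delta)$. Hence $\Gamma_0\le C\delta$.

By \eqref{eq:zeta} at $x$ and at $y$, on $B_{2r_j}(x)$ the measure $\bD\Upsilon_j$ has total variation at most $C\delta_jr_j^N$, and $\nabla\Upsilon_j\cdot\nabla v_{x,j}$ has mean modulus at most $C\delta_jr_j$. By (H2) and (H3), also $|\nabla(\Upsilon_{j+1}-\Upsilon_j)|\le C\delta_jr_j$ there. Lemma \ref{lem:compact}(iii), applied to the harmonic replacement of $\Upsilon_j$, gives
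\[
\Gamma_{j+1}\le\tfrac\theta4\Gamma_j+C\delta_jr_j.
\]
Since $\delta_j\le2\delta_{j+1}$, we get $\Gamma_k\le C\delta_kr_k$. By \eqref{eq:zeta} once more,
\[
2\Upsilon_k=\nabla\Upsilon_k\cdot\nabla(\zeta_{x,k}+\zeta_{y,k})+O(\delta_kr_k^2)
\]
in mean on $B_{2r_k}(x)$. This proves \eqref{eq:pyth}.
\end{proof}

\section{Correction of the coordinates}\label{sec:correct}

Errors of size $\delta$ at each scale lead only to H\"older estimates. We now use (H1)--(H5) to keep them from accumulating.

\begin{theorem}\label{thm:correct}
Let $u$ be $\delta$-adapted. There are a map $F_\Sigma:\Sigma\cap B_{5.2}(p)\to\R^n$ and matrices $M_k(x)$ with $|M_k(x)e|=(1+O(\delta))|e|_{x,k}$ such that the maps $\ell_{x,k}=F_\Sigma(x)+M_k(x)(u-u(x))$ satisfy
\begin{equation}\label{eq:coherent}
|\ell_{x,0}-u|\le C\delta,\qquad|\ell_{x,k}-\ell_{y,l}|\le C\delta r_k\quad\text{on }B_{2r_k}(x),
\end{equation}
whenever $\dist(x,y)\le r_k$ and $l\in\{k,k+1\}$. In particular, $|F_\Sigma(y)-\ell_{x,k}(y)|\le C\delta r_k$.
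\end{theorem}

\begin{proof}
Identify $\Sigma\cap B_{5.5}(p)$ with its image $\Omega\subset\R^n$ under $u$. Put
\[
\cE_k(y,t)=\{z:|z-y|_{y,k}<tr_k\}.
\]
By the remarks after Proposition \ref{prop:flat}, (H3)--(H5) apply to pairs $y,z\in\Omega$ with $z\in\cE_k(y,\frac12)$. For such pairs, and for consecutive values of $k$, the norms agree up to a factor $1+O(\delta)$. Let $\Omega_k$ be the set of points of $\Omega$ at Euclidean distance more than $(1-2^{-k})/20$ from $\partial\Omega$. Then $\cE_k(y,2)\subset\Omega_k$ for $y\in\Omega_{k+1}$.

\step{Step 1. The iteration.}
For each $k$, choose a maximal family of points $c_Q\in\Omega_{k+1}$ with disjoint ellipsoids $\cE_k(c_Q,10^{-3})$. We call $Q=\cE_k(c_Q,\frac1{10})$ a \emph{cell of level $k$}. The cells of one level have bounded overlap. Choose smooth functions $\chi_Q\ge0$, supported in $\cE_k(c_Q,10^{-2})$, that sum to $1$ on $\Omega_{k+1}$ and satisfy $|D^i\chi_Q|\le Cr_k^{-i}$ for $i\le2$ in the norm $|\cdot|_{c_Q,k}$.

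Pick $y_Q\in Q$ with $\sigma_k(y_Q)\le2\inf_Q\sigma_k$. Write $\tau_Q=\tau_{y_Q,k}$, and let $A_Q$ be the symmetric matrix of $\tau_Q^2$. For $y\in Q$, (H2), (H4) and (H5) give
\begin{equation}\label{eq:cell}
\begin{gathered}
\tau_Q\le C\tau_{y,k},\qquad\tau_{y,k}\le C(\tau_Q+\sigma_k(y)|\cdot|_{y,k}),\\
\tau_Q(y-y_Q)\le Cr_k\sigma_k(y),\qquad|A_Qe|^*_{y,k}\le C\sqrt\delta\,\tau_Q(e),
\end{gathered}
\end{equation}
where the star denotes the dual norm.

We shall choose $L$ large, then $K\gg L^2$, and then $\delta$ small, all in terms of $N$. Until the end of Step 3, the constants $C,c$ do not depend on $L$ or $K$. Put $\eps=K\delta$ and $\Lambda=L/\eps$. Define $\Phi_0=\mathrm{id}$, $M_k=D\Phi_k$ and
\begin{gather*}
\Phi_{k+1}(z)=\Phi_k(z)+\Lambda\sum_{Q\text{ of level }k}\chi_Q(z)\,B_QA_Q(z-y_Q),\\
B_Q=M_k(y_Q)^{-T}-M_k(y_Q)\,g_{y_Q,k}^{-1}.
\end{gather*}
Thus $M_{k+1}-M_k=\dot M_k:=\Lambda\sum_QB_QJ_Q$, where
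\begin{align*}
J_Q(z)e&=\chi_QA_Qe+d\chi_Q(e)\,A_Q(z-y_Q),\\
J_Q(z)^Te&=\chi_QA_Qe+A_Q(e,z-y_Q)\,d\chi_Q .
\end{align*}
We prove by induction that, for $y\in\Omega_k$ and all $e\in\R^n$,
\begin{equation}\label{eq:ind}
\bigl||M_k(y)e|^2-|e|_{y,k}^2\bigr|\le\eps_k(y)|e|_{y,k}^2,\qquad\eps_k(y)=\frac\eps2+L^2\sum_{j<k}\sigma_j(y)^2 .
\end{equation}
By (H1), this holds for $k=0$, and $\eps_k\le\eps$ for all $k$.

Assume \eqref{eq:ind} up to $k$. For cells of level $i\le k$ we then have $|B_Q|\le C\eps$ and $|\dot M_i|\le CL\delta$, in the norms of level $i$. Fix $y\in\Omega_{k+1}$ and drop it from the notation. Let $e$ be an eigenvector, in the sense that
\[
w=M_{k+1}e,\qquad M_{k+1}^Tw=(1+\lambda)g_{k+1}e,\qquad|e|_{k+1}=1.
\]
We already know that $|\lambda|\le2\eps$. We must show that $|\lambda|\le\eps_{k+1}$. Put $t=\tau_k(e)$.

\step{Step 2. Freezing the coefficients.}
For $j\le k$, let $\Xi_j$ be the maximum, over the cells $Q\ni y$ of level $j$, of
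\[
|M_j(y_Q)e-w|+|M_j(y_Q)^Tw-(1+\lambda)g_{y_Q,j}e|_j^* .
\]
For these cells, the definition of $B_Q$ gives
\begin{equation}\label{eq:Bw}
|B_Q^Tw+\lambda e|_j\le C\,\Xi_j .
\end{equation}
We claim that $\Xi_k\le CL\sqrt\delta\,t$.

Let $Q'\ni y$ have level $i\le k$. By (H2), $\sigma_i|e|_i\le\tau_i(e)\le3^{k-i}t$. By \eqref{eq:cell} and \eqref{eq:Bw},
\[
|J_{Q'}e|_i^*\le C\sqrt\delta\,3^{k-i}t,\qquad\tau_{Q'}(B_{Q'}^Tw)\le C\eps3^{k-i}t+C\sqrt\delta\,\Xi_i .
\]
Also, for any $e'$, both $J_{Q'}^Te'$ and $r_iD(J_{Q'}^Te')$ are bounded everywhere by $C\sqrt\delta\,\tau_{Q'}(e')$. Hence
\begin{equation}\label{eq:incr}
|\dot M_i(y)e|+|\dot M_i(y)^Tw|_i^*\le I_i:=CL\sqrt\delta\,3^{k-i}t+C\Lambda\delta\,\Xi_i .
\end{equation}

Now let $Q\ni y$ have level $j$, with $i<j\le k$. Then $|y_Q-y|_i\le(2\theta)^{j-i}r_i$. So every cell $Q'$ of level $i$ with $y_Q\in\operatorname{supp}\chi_{Q'}$ contains $y$. We obtain
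\begin{equation}\label{eq:incr2}
|(\dot M_i(y_Q)-\dot M_i(y))e|+|(\dot M_i(y_Q)-\dot M_i(y))^Tw|_i^*\le(2\theta)^{j-i}I_i .
\end{equation}
For the transpose, this is the derivative bound just stated. For the first term, write
\begin{align*}
(J_{Q'}(y_Q)-J_{Q'}(y))e={}&\bigl[\chi_{Q'}\bigr]_y^{y_Q}A_{Q'}e+\bigl[d\chi_{Q'}(e)\bigr]_y^{y_Q}A_{Q'}(y-y_{Q'})\\
&+d\chi_{Q'}|_{y_Q}(e)\,A_{Q'}(y_Q-y).
\end{align*}
Each summand has dual norm at most $C\sqrt\delta(2\theta)^{j-i}3^{k-i}t$. For the first two this follows from \eqref{eq:cell}. For the third, use $|e|_i\le2^{j-i}|e|_j$ and $\tau_i(y_Q-y)\le C3^{j-i}r_j\sigma_j$.

Since $M_0$ is constant,
\[
M_j(y_Q)-M_{k+1}(y)=\sum_{i<j}\bigl(\dot M_i(y_Q)-\dot M_i(y)\bigr)-\sum_{i=j}^k\dot M_i(y).
\]
By (H2) and (H3), $|(g_{y_Q,j}-g_{k+1})e|_j^*\le C\sqrt\delta\sum_{i=j}^k2^{i-j}3^{k-i}t$. With \eqref{eq:incr} and \eqref{eq:incr2}, this gives
\[
\Xi_j\le C\sqrt\delta\,3^{k-j}t+\sum_{i<j}(4\theta)^{j-i}I_i+\sum_{i=j}^k2^{i-j}I_i .
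\]
So $\Xi=\max_j3^{j-k}\Xi_j$ satisfies $\Xi\le CL\sqrt\delta\,t+C\Lambda\delta\,\Xi$. Since $\Lambda\delta=L/K$ is small, the claim follows.

\step{Step 3. Closing the induction.}
Sums in this step run over the cells $Q\ni y$ of level $k$. By \eqref{eq:cell} and Young's inequality,
\[
S:=\sum_Q(J_Qe)\cdot e\ge\sum_Q\chi_Q\tau_Q(e)^2-C\sigma_kt\ge ct^2-C\sigma_k^2 .
\]
By \eqref{eq:Bw} and Step 2,
\[
w\cdot\dot M_ke=\Lambda\sum_Q(J_Qe)\cdot B_Q^Tw=-\Lambda\lambda S+O(L^2K^{-1}t^2).
\]
Moreover, $|\dot M_ke|^2\le CL^2\delta t^2$, and $|e|_k^2=1+O(t^2)$ by (H3). We insert these estimates in the identity
\[
1+\lambda=|w|^2=|M_ke|^2+2w\cdot\dot M_ke-|\dot M_ke|^2.
\]
Since $L^2/K\le1$ and $L^2\delta\le1$, the result is
\[
\lambda(1+2\Lambda S)=|M_ke|^2-|e|_k^2+O(t^2).
\]
If $|\lambda|\le\eps/2$, there is nothing to prove. Otherwise $L\le2\Lambda|\lambda|\le4L$. Multiplying by the sign of $\lambda$ and using \eqref{eq:ind}, we get
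\[
|\lambda|\le\eps_k+(C-cL)t^2+CL\sigma_k^2\le\eps_k+L^2\sigma_k^2=\eps_{k+1}
\]
for $L$ large. This proves \eqref{eq:ind}.

\step{Step 4. The limit.}
We have $|\Phi_{j+1}-\Phi_j|\le C\delta r_j$. Hence $\Phi=\lim\Phi_j$ exists and $|\Phi-\Phi_k|\le C\delta r_k$. Also $|D\dot M_j|\le C\delta/r_j$ in the norms of level $j$. For $x\in\Sigma\cap B_{5.2}(p)$, in the norm $|\cdot|_{x,k}$, this gives
\[
|D^2\Phi_k|\le C\delta\sum_{j<k}4^{k-j}r_j^{-1}\le C\delta r_k^{-1}\quad\text{on }\cE_k(x,2).
\]
So $\Phi$ is $C\delta r_k$-close to $z\mapsto\Phi(x)+M_k(x)(z-x)$ on $\cE_k(x,2)$. The affine maps at $(x,k)$ and $(y,l)$ are then $C\delta r_k$-close on $\cE_{k+1}(y,1)$, and hence on $\cE_k(x,3)$. Take $F_\Sigma=\Phi\circ u$.
\end{proof}

\section{Adapted maps and Gromov--Hausdorff approximations}\label{sec:GH}

In this section we construct adapted maps with no loss in the power of $\delta$.

\subsection{Interior balls}

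\begin{proposition}\label{prop:interior}
In the interior case, let $B_{16}(p)$ be $\eta$-flat, and let $u:B_8(p)\to\R^N$ be harmonic and satisfy (A1). Then $u$ is $C\delta$-adapted, and there is a $C\delta$-chart $F:B_2(p)\to\R^N$ with $|F-u|\le C\delta$.
\end{proposition}

\begin{proof}
Put $\alpha(x,t)=\fint_{B_t(x)}|\bar G^{-1/2}G_u\bar G^{-1/2}-I|$, where $\bar G=\fint_{B_t(x)}G_u$. This quantity is invariant under invertible linear changes of $u$.

\step{Step 1.} We show that $u$ is $C\delta$-adapted under the additional assumption
\begin{equation}\label{eq:morrey}
\alpha(x,t)\le C\delta/t\qquad\text{for }x\in B_6(p),\ t\le10^{-2}.
\end{equation}
Telescoping gives $\fint_{B_t(x)}|G_u-I|\le C\delta/t$ for $t\le1$. For unit vectors $\xi$ we have $\bD|\nabla(\xi\cdot u)|^2\ge-C\delta\meas$ on $B_{7.5}(p)$. By (A1) and the local maximum principle, $u$ is locally $(1+C\delta)$-Lipschitz on $B_7(p)$. Therefore
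\[
w=\rho_x-\tfrac12(1-C\delta)|u-u(x)|^2
\]
is nonnegative on $B_1(x)$ and vanishes at $x$. It satisfies $\bD w\le f\meas$, where $f=C(\delta+|G_u-I|)$.

Let $\phi\in W^{1,2}_0(B_1(x))$ solve $-\Delta\phi=f$. The Gaussian heat kernel bounds \cite{JLZ16} imply that the Green function of $B_1(x)$ is at most $C\dist^{3/2-N}$. Thus $\phi\ge0$ and $\phi(x)\le C\delta$. The weak Harnack inequality for the superharmonic function $w+\phi$ gives $\int_{B_{0.9}(x)}w\le C\delta$. Testing with a cut-off function gives $|\bD w|(B_{0.8}(x))\le C\delta$. By Lemma \ref{lem:L1} and the gradient estimate, $\int_{B_{1/2}(x)}|\nabla w|\le C\delta$. Pairing $\nabla w$ with $\nabla u$ proves (A3).

The map $u$ is open and changes distances by $o(1)$, so $u(B_{0.9}(x))\supset B_{1/2}(u(x))$. Using its Lipschitz bound, we get
\[
V(x,\tfrac12)\ge2^N\int_{B_{0.9}(x)}\varphi(4|u-u(x)|^2)-C\delta\ge V_\HH-C\delta .
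\]
Now (A2) follows from \eqref{eq:drop}.

\step{Step 2.} We prove \eqref{eq:morrey}. Let $D(y)=7-\dist(p,y)$. Among the pairs with $y\in B_7(p)$ and $t\le D(y)/100$, choose one at which $D(y)^Nt\,\alpha(y,t)$ is at least half of its supremum. It suffices to bound this value by $C\delta$. Note that $\alpha=o(1)$ on all these pairs. Let $R=Lt$, with $L\ge1/r_0$ to be fixed.

Suppose first that $R\le D(y)/1000$. By the choice of $(y,t)$,
\[
\alpha(z,s)\le\beta R/s\quad\text{for }z\in B_{6R}(y),\ s\le8R,\qquad\text{where }\beta=2^{N+1}\alpha(y,t)/L .
\]
Rescale $R$ to $1$ and normalize $u$ on $B_8(y)$. By Step 1, the resulting map is $C(\beta+\delta)$-adapted. Then \eqref{eq:linear} gives $\alpha(y,t)\le C(\beta+\delta)$, with $C$ independent of $L$. For $L=L(N)$ large, this yields $\alpha(y,t)\le C\delta$.

If instead $R>D(y)/1000$, then $\fint_{B_t(y)}|G_u-I|\le C\delta D(y)^{-N}$ by (A1). Since $\alpha\le C$, this implies $\alpha(y,t)\le C\delta D(y)^{-N}$.

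\step{Step 3.} Let $F=F_\Sigma$ be given by Theorem \ref{thm:correct}. If $r_{k+1}<\dist(x,y)\le r_k$, then
\begin{equation}\label{eq:ratio}
|F(x)-F(y)|=|v_{x,k}(y)|+O(\delta)\dist(x,y).
\end{equation}
Together with $|F-u|\le C\delta$ and Proposition \ref{prop:flat}, this shows that $F$ is an $o(1)$-chart on $B_5(p)$.

Let $x$ be a point whose only tangent cone is $\R^N$; almost every point is of this kind. For $j\le k$ we have $|\nabla v_{x,k}|\le C2^{k-j}$ on $B_{r_j}(x)$. So every blow-up limit of $v_{x,k}/r_k$ is a harmonic map on $\R^N$ whose gradient grows sublinearly. It is therefore linear, and it is orthogonal by the normalization. By \eqref{eq:ratio}, the pointwise Lipschitz constants of $F$ and $F^{-1}$ are at most $1+C\delta$ almost everywhere. Both maps are Lipschitz, so both are locally $(1+C\delta)$-Lipschitz. Geodesics between points of $B_2(p)$ stay in $B_5(p)$, and segments between their images stay in $F(B_5(p))$. Hence $F$ is a $C\delta$-chart on $B_2(p)$.
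\end{proof}

\subsection{Linear estimates from a $\delta$-isometry}

\begin{proposition}\label{prop:GH}
In either case, let $\Psi:B_{16}(p)\to B^\HH_{16}(0)$ be a $\delta$-isometry. There is a $C\delta$-adapted map $u$ such that $|u-\pi\Psi|\le C\delta$, in mean on $B_8(p)$ and pointwise on $\Sigma\cap B_{5.5}(p)$. Consequently, in the interior case, $B_2(p)$ has a $C\delta$-chart that is $C\delta$-close to $\Psi$.
\end{proposition}

\begin{proof}
The last assertion follows from the first and Proposition \ref{prop:interior}. We write the two cases together, but the interior case is proved first: the boundary case uses it in Step 2.

In the boundary case, $\Psi(\partial X\cap B_{15}(p))$ and $\R^n$ lie within $C\delta$ of each other inside $B_{14}(0)$. Indeed, if $\Psi_N(x)\le\delta$, then $B_{C\delta}(x)$ is close to a half ball at its own scale, so it meets $\partial X$ by \cite[Theorem 6.1]{BNS22}. If $\Psi_N(x)\ge C\delta$, then $x$ is the center of an almost Euclidean ball, so its density exceeds $\frac12$.

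\step{Step 1. Distance coordinates.}
Fix $x\in Z$. Let $P\subset\R^n$ be a finite family consisting of $0$, the points $\pm e_i$ and $\pm(e_i+e_j)$, the vertices of a fixed polytope lying between $B_{11}(0)$ and $B_{12}(0)$, and one more element $q_*=\pi\Psi(x)$. For $q\in P$ choose $\hat q\in\Sigma$ with $|\Psi(\hat q)-q|\le C\delta$, taking $\hat q_*=x$ and the others independently of $x$. Write $\rho_q$ for $\rho_{\hat q}$, and define on $B_{16}(p)$
\[
\mathbf x_i=\rho_0-\rho_{e_i}+\tfrac12\quad(i\le n),\qquad\zeta=\rho_0-\tfrac12|\mathbf x|^2,\qquad R_q=\rho_q-\rho_0+q\cdot\mathbf x-\tfrac12|q|^2 .
\]
Then $\mathbf x=\pi\Psi+O(\delta)$, $\zeta=\frac12|\Psi-\pi\Psi|^2+O(\delta)$ and $R_q=O(\delta)$. The measures $\nu_q=(N+C\delta)\meas-\bD\rho_q$ are nonnegative. With $\nu=\sum_q\nu_q$, we have $|\bD\mathbf x|+|\bD R_q|\le C\nu$.

Put $\mathcal R=\delta+\sum_q|\nabla R_q|$. The identity $|\nabla\rho_q|^2=2\rho_q$ gives
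\[
G_{\mathbf x}(q,q)-|q|^2-2q\cdot(\nabla\rho_0\cdot\nabla\mathbf x-\mathbf x)=O(\mathcal R).
\]
Using this for $q=\pm e_i$ and $q=\pm(e_i+e_j)$, we find that, for all $q\in P$,
\begin{equation}\label{eq:top}
G_{\mathbf x}=I+O(\mathcal R),\quad\nabla\rho_q\cdot\nabla\mathbf x=\mathbf x-q+O(\mathcal R),\quad\nabla\rho_q\cdot\nabla\zeta=2\zeta+O(\mathcal R).
\end{equation}

\step{Step 2. An integral identity.}
On $B^{\R^n}_{10.5}(0)$ choose functions $\lambda_q\ge c$, smooth and with bounded derivatives, such that $\sum_q\lambda_q=1$ and $\sum_q\lambda_q(y)q=y$. They exist because this ball lies well inside the polytope. Let $(a,R)$ be either $(0,10)$ or $(q_*,\frac12)$. Take a smooth $\chi\ge0$ that equals $1$ on $(-\infty,1]$ and $0$ on $[1.1,\infty)$, and set
\[
\psi=\psi(\mathbf x,\zeta)=\chi\Bigl(\frac{2\zeta}{R^2}\Bigr)\int_0^1\varphi\Bigl(\frac{|\mathbf x-a|^2+2t^2\zeta}{R^2}\Bigr)\di t .
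\]
This function is supported in $B_{15}(p)$. It is smooth and nonnegative in $(\mathbf x,\zeta)$, so $|D\psi|^2\le C\psi$. We test $\nu_q$ with $\psi\lambda_q(\mathbf x)$, use \eqref{eq:top}, and sum over $q$. Since $\sum_q\lambda_q(y)(y-q)=0$, and hence $\sum_qD\lambda_q(y)\cdot(y-q)=-n$, we get
\begin{equation}\label{eq:test}
c\int\psi\di\nu\le\mathcal I+C\Bigl(\int\psi\mathcal R^2\Bigr)^{1/2}+C\delta,\qquad\mathcal I=\int\bigl((N-n)\psi+2\zeta\,\partial_\zeta\psi\bigr).
\end{equation}
In the interior case, $\mathcal I=O(\delta)$.

In the boundary case, use coordinates $(y,z)$ on $\R^N_+$ and substitute $\zeta=z^2/2$. The integrand of $\mathcal I$ becomes $\partial_z(z\psi)=\phi_0-\phi_1$, where $\phi_0=\varphi((|y-a|^2+z^2)/R^2)$. The function $\phi_1$ is smooth, is supported in $\{z\ge R\}$, and has the same integral over $\R^N_+$ as $\phi_0$. The interior case provides $C\delta$-charts, $C\delta$-close to $\Psi$, on balls of definite size around the support of $\phi_1\circ\Psi$. A partition of unity then gives $\int\phi_1\circ\Psi=\int_{\R^N_+}\phi_1+O(\delta)$. Therefore
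\begin{equation}\label{eq:I}
\mathcal I=R^N\bigl(V(\hat a,R)-V_\HH\bigr)+O(\delta).
\end{equation}
By \eqref{eq:drop}, $\mathcal I\le C\delta$ in this case too.

\step{Step 3. Absorption.}
Put $\vartheta=\int\psi\di\nu$. Test $\bD R_q$ with $\psi R_q$, and use $R_q=O(\delta)$ and $|\nabla\psi|^2\le C\psi$. This gives $\int\psi\mathcal R^2\le C(\delta\vartheta+\delta^2)$. So \eqref{eq:test} becomes
\[
c\vartheta-\mathcal I\le C\sqrt{\delta\vartheta}+C\delta.
\]
It follows that $\vartheta\le C\delta$ and $\mathcal I\ge-C\delta$.

The choice $(a,R)=(0,10)$ gives $\nu(B_9(p))+\int_{B_9(p)}\mathcal R\le C\delta$. Let $u$ be the harmonic replacement of $\mathbf x$ on $B_9(p)$. By Lemma \ref{lem:L1} it is $C\delta$-close to $\mathbf x$ in $W^{1,1}$, and it is $C$-Lipschitz on $B_8(p)$. Now \eqref{eq:top} gives (A1), and it gives (A3) in the form $T_xu=u-\pi\Psi(x)+O(\delta)$ in mean. The bounds on $\nabla R_{q_*}$ for two points of $Z$ give (A4).

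In the interior case, (A2) follows from Proposition \ref{prop:interior}. In the boundary case, it follows from \eqref{eq:drop} and \eqref{eq:I} with $(a,R)=(q_*,\frac12)$. Finally, \eqref{eq:linear} with $k=0$ gives $T_xu=u-u(x)+O(\delta)$ in mean on $B_{r_0}(x)$. Hence $u(x)=\pi\Psi(x)+O(\delta)$.
\end{proof}

\section{Lipschitz regularity up to the boundary}\label{sec:boundary}

It remains to extend $F_\Sigma$ from $\partial X$ to $X$. We do so by gluing charts on Whitney balls. Two uniformly close charts may rotate against each other at small scales, so a partition of unity is not enough. The next lemma handles this by smoothing at a variable scale. Its induction over finitely many classes of balls is the one familiar from Reifenberg type constructions.

\begin{lemma}[Gluing]\label{lem:glue}
Let $X,Y$ be proper length spaces and $A\subset X$. Let $s:X\to[0,\infty)$ be $10^{-3}$-Lipschitz and positive on $A$, and let $\Theta:\bigcup_{x\in A}B_{20s(x)}(x)\to Y$ be a map. Suppose that for each $x\in A$ there are $\eps$-charts $\psi$ of $B_{20s(x)}(x)$ and $\psi'$ of $B_{30s(x)}(\Theta(x))$, both into $\R^N$ or both into $\R^N_+$, such that $\psi'\circ\Theta$ is defined on $B_{20s(x)}(x)$ and is $\eps s(x)$-close to $\psi$.

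If $\eps\le\eps(N)$, there is a map $F:\bigcup_{x\in A}B_{s(x)/2}(x)\to Y$ that is a $C\eps$-chart on each of these balls and satisfies $\dist(F,\Theta)\le C\eps s$.
\end{lemma}

\begin{proof}
Choose a maximal family of points $x_i\in A$ with disjoint balls $B_{s_i/10}(x_i)$, where $s_i=s(x_i)$. Each ball $B_{s(x)/2}(x)$ lies in some $B_{s_i}(x_i)$. Divide the family into $J\le C$ classes so that, within one class, the balls $B_{7s_i}(x_i)$ are disjoint. Let $U_j$ be the union of the balls $B_{(2-j/J)s_i}(x_i)$ over the first $j$ classes. Starting from $U_0=\emptyset$, we construct maps $F_j:U_j\to Y$ that are locally $C\eps$-charts and satisfy $\dist(F_j,\Theta)\le C\eps s$.

Fix $x_i$ in class $j+1$, with charts $\psi,\psi'$, and rescale so that $s_i=1$. The map $f=\psi'F_j\psi^{-1}$ is $C\eps$-close to the identity on $U=\psi(U_j\cap B_{20}(x_i))$. If the model is $\R^N_+$, extend $U$ and $f$ by reflection. Let $t_0=1/(100J)$.

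Choose two Lipschitz functions of the distance from $\psi(x_i)$, extended evenly in the half space case. The function $t$ equals $t_0$ up to distance $4$ and decreases linearly to $0$ at distance $5$. The function $\chi$ equals $0$ up to distance $3$ and increases linearly to $1$ at distance $4$. Let $\varrho$ be a radial mollifier supported in the unit ball. At points $y$ with $\bar B_{10t_0}(y)\subset U$, put
\[
f_*(y)=\int f(y+t(y)z)\varrho(z)\di z,\qquad\tilde f(y)=y+\chi(y)(f_*(y)-y).
\]

The map $f$ is a $C\eps$-chart on $B_{5t_0}(y)$. By Lemma \ref{lem:iso}, it is $C\eps t(y)$-close to an isometry on $B_{3t(y)}(y)$. This has two consequences. First, $|f_*-f|\le C\eps t$. Second, on $B_{t(y)/2}(y)$ the map $f_*$ differs from that isometry by a $C\eps$-Lipschitz map. For nearby points $y,y'$, use the first fact if $t(y)\le2|y-y'|$ and the second otherwise. This shows that $f_*$ is locally a $C\eps$-chart. Where $t\ge t_0/2$, the isometry can be taken to be the identity. Hence $\tilde f$ is locally a $C\eps$-chart as well.

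In the half space case, $\tilde f$ commutes with the reflection. If $B_{20t_0}(y)\subset U$, it is injective on $B_{t_0}(y)$ and $C\eps$-close to the identity. It therefore preserves the hyperplane and each of its two sides at such points.

Define $F_{j+1}$ as $\psi'^{-1}\psi$ on $U_{j+1}\cap B_2(x_i)$, and as $\psi'^{-1}\tilde f\psi$ on the rest of $U_{j+1}\cap B_6(x_i)$. The second expression makes sense: the old balls have shrunk, so $B_{20t_0}(\psi(x))\subset U$ at these points $x$. Do this for every $x_i$ in class $j+1$, and set $F_{j+1}=F_j$ elsewhere. The definitions match, because $\tilde f=\mathrm{id}$ up to distance $3$ and $\tilde f=f$ beyond distance $5$.

Take $F=F_J$. It is a $C\eps$-chart on balls of radius $cs$ centered in its domain. For pairs at distance at least $cs$, the estimate follows from $\dist(F,\Theta)\le C\eps s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
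Take $u$ from Proposition \ref{prop:GH}, and $F_\Sigma$ and $\ell_{x,k}$ from Theorem \ref{thm:correct}.

\step{Step 1. Charts on Whitney balls.}
Let $y\in B_5(p)\setminus\partial X$ and $h=\dist_{\partial X}(y)$. Suppose first that $h\le r_1$. Choose a nearest point $x\in\partial X$ and $k\ge0$ with $r_{k+2}<h\le r_{k+1}$. By Proposition \ref{prop:flat}, the ball $B_{h/2}(y)$ is almost Euclidean, and on it $z=\sqrt{2\zeta_{x,k}}$ equals $\dist_{\partial X}+o(1)h$. Put $W_y=(\ell_{x,k},z)$. We have
\[
\nabla z=z^{-1}\nabla\zeta_{x,k},\qquad\bD z=z^{-1}\bigl(\bD\zeta_{x,k}-|\nabla z|^2\meas\bigr).
\]
So \eqref{eq:linear} and \eqref{eq:zeta} give
\[
\fint_{B_{h/2}(y)}|G_{W_y}-I|+h^{1-N}|\bD W_y|(B_{h/2}(y))\le C\delta .
\]
Apply Proposition \ref{prop:interior}, with unit length $h/32$, to the harmonic replacement of $W_y$ on $B_{h/2}(y)$. We obtain a $C\delta$-chart
\begin{equation}\label{eq:whitney}
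\psi_y:B_{h/16}(y)\to\R^N\qquad\text{with}\qquad\fint_{B_{h/16}(y)}|\psi_y-W_y|\le C\delta h .
\end{equation}
If $h>r_1$, put $W_y=\Psi$. Then \eqref{eq:whitney} holds by the interior case of Proposition \ref{prop:GH}.

\step{Step 2. Compatibility.}
Let $\dist(y,y')\le h/200$. We claim that $|W_y-W_{y'}|\le C\delta h$ in mean on $B_{h/20}(y')$. If both points lie within $r_1$ of $\partial X$, their indices $k$ differ by at most one and their nearest boundary points are within $3h$ of each other. The claim then follows from \eqref{eq:coherent}, \eqref{eq:pyth} and (H3). Otherwise, each of the two maps is either $\Psi$ or has $k=0$. In the latter case it equals $\Psi+O(\delta)$ in mean, by Proposition \ref{prop:GH} and $\Psi_N(x)=O(\delta)$.

So $\psi_y\psi_{y'}^{-1}$ is $C\delta h$-close to the identity in mean. By Lemma \ref{lem:iso}, it is also uniformly $C\delta h$-close to an isometry. Hence $|\psi_y(y')-\psi_{y'}(y')|\le C\delta h$.

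We can therefore apply Lemma \ref{lem:glue} with $Y=\R^N$, $A=B_{4.9}(p)\setminus\partial X$, $s=\dist_{\partial X}/4000$ and $\Theta(y)=\psi_y(y)$. Extend the resulting map $F$ to $\partial X$ by $(F_\Sigma,0)$.

\step{Step 3. A first biLipschitz bound.}
For $h\le r_1$, both maps in \eqref{eq:whitney} are $C$-Lipschitz, so $F(y)=W_y(y)+o(1)h$. For $h>r_1$, we have $F(y)=\Psi(y)+O(\delta)$. Hence $F_N=(1+o(1))\dist_{\partial X}$. Summing \eqref{eq:coherent} over the scales gives $F=\Psi+o(1)$, and also
\[
F=(\ell_{x_0,j},\dist_{\partial X})+o(1)r_j\quad\text{on }B_{r_j/2}(x_0),\qquad\text{for }x_0\in\partial X\cap B_{4.85}(p),\ j\ge1 .
\]
By Proposition \ref{prop:flat}, $F$ changes distances on this ball by at most $o(1)r_j$.

Let $y,y'\in B_{4.8}(p)$ and $d=\dist(y,y')$. If $d<s(y)/2$, Lemma \ref{lem:glue} applies to the pair. Otherwise both points lie within $Cd$ of one boundary point. For small $d$ we then use the last estimate with $r_j$ comparable to $d$, and for $d\ge c$ we use $F=\Psi+o(1)$. In all cases, $|F(y)-F(y')|=(1+o(1))d$.

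\step{Step 4. The sharp constant.}
The map $F$ is Lipschitz, and it is locally $(1+C\delta)$-Lipschitz outside the null set $\partial X$. By the Sobolev-to-Lipschitz property, it is $(1+C\delta)$-Lipschitz on $B_2(p)$.

Let $D=B_4(F(p))\cap\{x_N>0\}$. The set $F(B_{4.5}(p)\setminus\partial X)\cap D$ is nonempty and open. It equals $F(\bar B_{4.4}(p))\cap D$, so it is also closed in $D$. Hence the image of $F$ contains $D$, and by compactness it contains $\bar D$. On the convex set $D$, the inverse of $F$ is locally $(1+C\delta)$-Lipschitz. It is therefore $(1+C\delta)$-Lipschitz on $\bar D$. Thus $F:B_2(p)\to\R^N_+$ is a $C\delta$-chart, and $F_N$ vanishes exactly on $\partial X$.

The map $\Psi F^{-1}$ changes distances by at most $C\delta$, and it is $C\delta$-close to the identity on $\{x_N>2r_1\}$. By Lemma \ref{lem:iso}, $|F-\Psi|\le C\delta$ on $B_2(p)$. This proves (i).

For (ii), note that $F(\partial X\cap B_r(x))$ lies between two concentric balls of $\R^{N-1}$ with radii $(1\pm C\delta)r$, and that $F$ changes $\haus^{N-1}$ by a factor $1+O(\delta)$.
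\end{proof}

\begin{remark}\label{rm:local}
Let $p\in\partial X$, and run the construction on $B_{r_1/2}(p)$ in place of $B_5(p)$. The case $h>r_1$ does not occur, so $\Psi$ is not needed. Thus any $\delta$-adapted map gives a $C\delta$-chart $B_{r_1/10}(p)\to\R^N_+$ that sends $p$ to $0$.
\end{remark}

\section{Structure and stability}\label{sec:conseq}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Every point outside $\mathcal S^{N-2}$ has $\R^N$ or $\R^N_+$ as a tangent cone. After rescaling, Proposition \ref{prop:GH} or Theorem \ref{thm:main} gives an $\eps$-chart around it. Let $C_\eps$ be the complement of the union of the domains of these charts. The interior charts avoid $\partial X$, since the density exceeds $\frac12$ on their domains. The other charts send exactly the points of $\partial X$ to $\partial\R^N_+$. The bound $\dim_H\mathcal S^{N-2}\le N-2$ is proved in \cite{DPG18}.
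\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
We may assume that $p\in\partial X$. The Bishop--Gromov inequality and \eqref{eq:drop}, applied at all scales, give $\int_0^\infty\kappa(x,r)\frac{\di r}r\le C\delta$ for every $x\in\partial X$. By \cite[Theorem 8.2]{BNS22}, the ball $B_{16}(p)$ is $\eta$-flat in every rescaling of $X$, where $\eta\ge\delta$ and $\eta\to0$ as $\delta\to0$.

Fix one rescaling. Proposition \ref{prop:GH} gives a $C\eta$-adapted map, and for this map $\delta_k\le C(2^{-k}\eta+\delta)$. Fix $k$ with $2^{-k}\le\delta$, and rescale again so that $r_k$ becomes $20$. By \eqref{eq:linear}, \eqref{eq:pyth}, (H2) and (H3), the rescaled map $v_{p,k}$ is $C\delta$-adapted. So Remark \ref{rm:local} applies.

The first rescaling was arbitrary. Hence every ball $B_R(p)$ has a $C\delta$-chart into $\R^N_+$ that sends $p$ to $0$. Its image contains $B^{\R^N_+}_{R/2}(0)$. Let $R\to\infty$ and apply the Arzel\`a--Ascoli theorem.
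\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stability}]
In this proof, constants depend on $M$. Let $s=\sqrt\delta$, let $\Theta:X\to M$ be a $2\delta$-isometry, and let $x\in X$.

If $\dist(\Theta(x),\partial M)\ge200s$, let $\psi'$ be normal coordinates at $\Theta(x)$. Put $p=x$ and take $10s$ as the unit of length. Otherwise, let $\psi'$ be Fermi coordinates at a point $q\in\partial M$ nearest to $\Theta(x)$. Choose $p$ with $\dist(\Theta(p),q)\le2\delta$, and take $200s$ as the unit of length.

In both cases $\psi'$ is a $Cs$-chart on the ball of $20$ units. In the new units, $\psi'\circ\Theta$ is $Cs$-close to a $Cs$-isometry from $B_{16}(p)$ to the model ball, because $\delta/s=s$. Proposition \ref{prop:GH} or Theorem \ref{thm:main} then gives a $Cs$-chart of $B_{20s}(x)$ that is $Cs^2$-close to $\psi'\circ\Theta$ in the original units.

Lemma \ref{lem:glue}, with $A=X$ and $\eps=Cs$, gives a map $F:X\to M$ that is a $Cs$-chart on every ball of radius $s/2$ and satisfies $\dist(F,\Theta)\le C\delta$. These two properties make $F$ injective. Its image is open and compact, so $F$ is onto. Since $X$ and $M$ are length spaces, the local bounds on $F$ and $F^{-1}$ hold globally. As in the proof of Theorem \ref{thm:structure}, $\partial X$ is the manifold boundary of $X$. Hence $F(\partial X)=\partial M$.
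\end{proof}

\end{document}
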